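# Kolmogorov's conjecture on oscillatory motions in the collinear planetary problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a star and two light planets moving on a line, on the same side of the star, the inner planet being the heavier. We prove that oscillatory motions exist and that, together with the bounded motions, they form a set of measure zero. This settles Kolmogorov's conjecture for the collinear three-body problem on an open set of masses.

## 1. Introduction and results

This paper concerns the motions of three gravitating bodies which never break up. In Chazy's classification [4] they are of two kinds. A *bounded* motion keeps a bounded diameter. In an *oscillatory* motion one body makes arbitrarily long excursions, but always comes back. Whether oscillatory motions can have positive measure is a long-standing question of celestial mechanics.

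The question resembles that of Fermi acceleration. The distant body behaves like a ball bouncing on an oscillating plate, and after a long flight its phase at the next encounter is very sensitive to its energy. For a ball in a confining power-law potential, Dolgopyat [6] and De Simoi [5] used this sensitivity to show that accelerating orbits form a null set for a range of exponents. We prove an analogous result for the three-body problem on a line.

Let masses $m_0,m_1,m_2>0$ occupy positions $q_0\le q_1\le q_2$, with the center of mass at the origin and gravitational constant $1$. Double collisions are regularized, as usual, by an elastic bounce. We call a collision *inner* if $q_0=q_1$ and *outer* if $q_1=q_2$. A regularized solution can end only at a triple collision, and the initial conditions for which it does have measure zero (McGehee [13]).

A solution defined for all $t\ge0$ is *trapped* if
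$$\liminf_{t\to\infty}\,(q_2-q_0)<\infty .$$
A trapped solution is bounded if the upper limit is also finite, and oscillatory otherwise. We recall the results closest to our question; none of them is used below.

**Theorem 1.1** (Sitnikov [17], Alekseev [1]). *Oscillatory motions exist in the spatial isosceles problem when the mass on the axis is small.*

**Theorem 1.2** (Saari–Xia [16]). *Oscillatory motions exist in the collinear problem for suitable masses.*

Existence is also known in the planar problems [8, 9]. The collinear phase space and its symbolic dynamics are studied in [14, 11], and numerically in [10]. These constructions produce some oscillatory motions, but give no upper bound on the set of all of them. That set can be large.

**Theorem 1.3** (Gorodetski–Kaloshin [7]). *For certain eccentricities, the oscillatory motions of the Sitnikov problem have full Hausdorff dimension.*

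The following is nevertheless expected.

**Conjecture 1.4** (Kolmogorov; see [2, 7]). *The oscillatory motions of the three-body problem have Lebesgue measure zero.*

To our knowledge, this has not been proved in any version of the problem in which oscillatory motions exist. We prove it in the following one.

**Main Theorem.** *For every compact $J\subset(0,1)$ there is $\mu_0>0$ with the following property. If*
$$m_2/m_1\in J,\qquad m_1/(m_0+m_1)<\mu_0,$$
*then the trapped solutions of the collinear three-body problem have measure zero, both in phase space and on each energy level.*

Together with McGehee's theorem and time reversal, this shows that almost every solution exists for all time and satisfies $q_2-q_0\to\infty$ as $t\to\pm\infty$. The proof also identifies every solution which is trapped in both directions of time.

**Theorem 1.5.** *Let the masses be as in the Main Theorem and fix a negative energy. For every sequence $(n_k)_{k\in\mathbb Z}$ of positive integers there is exactly one solution whose successive outer collision times $(t_k)_{k\in\mathbb Z}$ satisfy $t_0=0$ and which has $n_k$ inner collisions in $(t_k,t_{k+1})$. Up to time translation, these are precisely the solutions trapped in both directions of time. Such a solution is oscillatory as $t\to+\infty$ if and only if $\sup_{k\ge0}n_k=\infty$.*

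The hypothesis $m_2<m_1$ determines the sign of a coefficient in Section 3, and our argument fails without it. The threshold $\mu_0$ comes from compactness and is not explicit. We make no claim about other masses, or about the planar and spatial cases of Conjecture 1.4.

As in [5], whose terminology we borrow, we iterate expanding curves outside a critical set, examine that set through two consecutive iterates, and show that almost no orbit avoids it. The expansion comes from Wojtkowski's quadratic form for falling balls [18], which applies in the limit of vanishing planetary masses. We deform this form so that it survives mutual gravitation, uniformly up to infinity. The variables at infinity are modeled on McGehee's [12], and the final horseshoe arguments are classical [15, 3].

## 2. Proof of the Main Theorem

When the planetary masses vanish, the planets follow Kepler motions and collide elastically. The true system is a singular perturbation of this limit. Near a triple collision, or when the planets meet slowly, the limit gives no control of derivatives. We cover these events by two critical sets and show that an orbit entering either is ejected within two iterates, in the future or in the past. This takes the place of the Poincaré recurrence argument of [5, 6]. It then remains to estimate the orbits that avoid the critical sets.

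### 2.1. The return map

Normalize the masses as $m_0=1-\mu$, $m_1=\mu$, $m_2=\lambda\mu$, with $\lambda\in J$. Put
$$M=1+\lambda\mu,\qquad a=\frac1{1+\lambda},\qquad b=1-a<a .$$
"For small $\mu$" always means uniformly in $\lambda\in J$; accordingly, compactness arguments include $\lambda$ among the variables. The letter $C$ denotes constants whose value may change.

Let $x=q_1-q_0$ and $y=q_2-q_1$. We use the two Jacobi distances $r=y+(1-\mu)x$ and $Z=x+by$, and write $u=\dot x$, $v=\dot r$. Newton's equations give
$$\ddot x=-\frac1{x^2}+f,\quad f=\frac{\lambda\mu}{y^2}-\frac{\lambda\mu}{(x+y)^2},\qquad \ddot r=-M\Big(\frac{1-\mu}{(x+y)^2}+\frac\mu{y^2}\Big), \tag{2.1}$$
$$\ddot y=-\frac{(1+\lambda)\mu}{y^2}+\frac{1-\mu}{x^2}-\frac{1-\mu}{(x+y)^2},\qquad \ddot Z=-M\Big(\frac a{x^2}+\frac b{(x+y)^2}\Big). \tag{2.2}$$
The total energy is $\mu E$, where
$$E=(1-\mu)h_1+\lambda\Big[\frac{v^2}{2M}-\frac{1-\mu}{x+y}-\frac\mu y\Big],\qquad h_1=\frac{u^2}2-\frac1x. \tag{2.3}$$

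**Lemma 2.1.** *A trapped solution has $E<0$ and infinitely many future collisions of each kind.*

*Proof.* If $E\ge0$, the Lagrange–Jacobi identity gives $\ddot I\ge C^{-1}I^{-1/2}$ for the moment of inertia $I$. Since $\dot I$ is continuous at double collisions, $I\to\infty$.

If outer collisions cease, then eventually $\ddot r\le-C^{-1}r^{-2}$. A positive function with this property on a half-line increases to infinity. If inner collisions cease, the same argument applies to $Z$. ∎

By scaling we take $E=-1$, unless stated otherwise. A state of inner collision is determined by a point $z$ of
$$\Sigma=\{(r,v):r>0\}.$$
Let $T$ be the return map to $\Sigma$, where it is defined. The *type* of $z$ is the number of outer collisions between $z$ and $Tz$. The map $T$ is smooth and preserves $dr\wedge dv$, which is a multiple of the symplectic form restricted to $\Sigma$. Time reversal gives $T^{-1}=\iota T\iota$, where $\iota(r,v)=(r,-v)$. We set
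$$w=v\sqrt r,\qquad h=\frac{v^2}2-\frac1r,\qquad \epsilon=r^{-1/2}.$$

For $\mu=0$ we define $T$ by the following *limit system*. Both $x$ and $r$ obey Kepler's law $\ddot q=-q^{-2}$, and $h_1+\lambda h=E$. When $x=r$, the velocity $V=au+bv$ is preserved and $d=u-v$ changes sign. Marking values after the bounce by $+$, we have
$$v=V-ad,\qquad v^+=V+ad=2au-(a-b)v. \tag{2.4}$$
A point is *regular* if its limit motion reaches the next inner collision with $r>0$ after at most one outer collision, at which $x>0$ and $d>0$.

Let $P=\pi/\sqrt2$ be the Kepler period at energy $-1$. The next lemma is proved in Appendix A.

**Lemma 2.2.**

(a) *Suppose $z$ is regular for $(\lambda,E)$, where $E\le0$. Near $(z,\lambda,E,\mu=0)$, the map $T$ is defined and has constant type, and $T$ and $DT$ are jointly continuous in all these variables.*

(b) *If a limit motion has no collision in $(0,t]$, neither do the motions with nearby $(z,\lambda,\mu)$. Their state at time $t$ depends continuously on these variables.*

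(c) *There is $\epsilon_0>0$ such that, for small $\mu$, the points with $\epsilon\le\epsilon_0$ and $|w|\le2$ have type $0$ and satisfy*
$$T(r,v)=(r+\epsilon A,\ v+\epsilon^4B).$$
*Here $A$ and $B$ are smooth in $(\epsilon,w,\lambda,\mu)$ up to $\epsilon=0$. At $\epsilon=\mu=0$ we have $A=Pw$ and $B=-P$.*

To find the regular points, ignore outer collisions for a moment. The two planets of the limit system would reach the star at the times
$$t_{\rm in}=2\pi\big(2+2\lambda h\big)^{-3/2},\qquad t_{\rm out}=\int_{-\infty}^v\Big(\frac{s^2}2-h\Big)^{-2}ds. \tag{2.5}$$
Here $t_{\rm in}=\infty$ if $1+\lambda h\le0$, and $t_{\rm out}=\infty$ if $h\ge0$ and $v>0$. They are never both infinite. Define the continuous function
$$\Theta=1/t_{\rm in}-1/t_{\rm out}.$$

The acceleration $\ddot y=x^{-2}-r^{-2}$ has the sign of $y=r-x$. A zero of $y$ at positive distance from the star is simple, by uniqueness of Kepler solutions, and $|y|$ increases after it. Thus $y$ vanishes before $\min(t_{\rm in},t_{\rm out})$ exactly when $t_{\rm out}<t_{\rm in}$.

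In that case $y$ increases after the bounce. The inner planet then returns to the star: otherwise $0<u^+<v^+$ and $0\le h_1^+<h^+$, contradicting $E<0$. We conclude that:

- if $\Theta>0$, the point is regular of type $0$;
- if $\Theta<0$, the point is regular of type $1$;
- if $\Theta=0$, the next collision of the limit motion is triple.

### 2.2. Critical sets

**Lemma 2.3** (Ejection).

(a) *There are $r_*>0$ and $w_1\in(\sqrt2,2)$ such that, for small $\mu\ge0$, every $z$ with $r\le r_*$ and $-w_1\le w\le0$ has type $1$ and satisfies $w(Tz)>w_1$.*

(b) *Given $w_*>\sqrt2$, for small $\mu$ every $z$ with $w\ge w_*$ has type $0$ and satisfies $w(Tz)>w(z)$.*

*Proof.* (a) Rescale the solution so that the initial distance $r$ becomes $1$. This preserves $w$ and changes the energy to $-r$.

Consider first $E=\mu=0$ and $z=(1,v)$ with $-\sqrt2\le v\le0$. Then $h\le0\le h_1$, so the falling outer planet meets the rising inner one at some distance $\rho>0$. There $v<0$ and $u\ge\sqrt{2/\rho}$. By (2.4),
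$$v^+\ge2au>\sqrt{2/\rho}.$$
Hence $h^+>0>h_1^+$, the inner planet returns, and $w(Tz)>\sqrt2$. These initial points form a compact family of regular points. Lemma 2.2(a) therefore gives the assertion.

(b) Choose $\nu<1$ with $\nu^{3/2}w_*>\sqrt2$. Follow the solution as long as $x\le\nu r$ and $w\ge w_*$. Then $y\ge(1-\nu)r$ and $x+y\ge r$. For small $\mu$, (2.1) gives
$$\dot w=r^{-3/2}\big(w^2/2+r^2\ddot r\big)\ge r^{-3/2}\big(w_*^2/2-1-C\mu\big)>0.$$
The bracket in (2.3) is likewise positive, so $h_1<-1$. It follows that $x<1$ and $u\sqrt x\le\sqrt2$. Comparing this with $v\sqrt r\ge w_*$ and integrating, we obtain
$$x^{3/2}\le(\sqrt2/w_*)\,r^{3/2}<(\nu r)^{3/2}.$$
Thus both assumed inequalities persist, and no outer collision occurs. Finally $\ddot x\le-(1-C\mu)x^{-2}\le-1/2$, so the next inner collision does occur. ∎

Put $\hat D=\{r\ge r_*,\ |w|\le w_1\}$. The *critical set of order 2* is
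$$\mathcal C_2=\{z\in\hat D:|\Theta(z)|\le\eta\},$$
with $\eta$ chosen as follows.

**Lemma 2.4.** *There is $\eta>0$ such that the following hold for small $\mu$.*

(a) *$\mathcal C_2$ is compact. On it $\Theta$ is smooth, with positive partial derivatives in the coordinates $(v,h)$.*

(b) *If $z\in\mathcal C_2$ and $Tz$ is defined, then $r(Tz)<r_*$.*

(c) *If $z\in\hat D$ and $|\Theta(z)|=\eta$, then $Tz$ is defined and $v(Tz)<0$.*

(d) *$\Theta<-\eta$ on $\{r=r_*,\ -w_1\le w\le0\}$, and $\Theta>\eta$ on $\{w\ge\sqrt2\}$.*

*Proof.* As $r\to\infty$ in $\hat D$, we have $h\to0$ and $t_{\rm out}\to\infty$, so $\Theta\to1/P$. Hence $\mathcal C_2$ is compact for small $\eta$, and shrinks to $\hat D\cap\{\Theta=0\}$ as $\eta\to0$. Both times in (2.5) are finite near this last set, and differentiating (2.5) proves (a).

The first set in (d) is compact and has $\Theta<0$, by Lemma 2.3(a) with $\mu=0$. On the second set $\Theta\ge1/P$. This proves (d).

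Now take a point of $\hat D$ with $\Theta=0$. At a time $t$ shortly before its limit motion reaches triple collision,
$$Z<br_*,\qquad u<0,\quad v<0,\quad\dot Z<0,\qquad 3u^2>2(h-h_1).$$
By Lemma 2.2(b), these inequalities hold at time $t$ for nearby points and small $\mu$, with no earlier collision. The function $Z$ is $C^1$ at outer collisions, and by (2.2) it is concave until the next inner collision. At that collision $br=Z<br_*$. Compactness gives (b).

For the same nearby points with $\mu=0$, both planets keep falling after time $t$. If they collide, then at that moment
$$v^2=u^2+2(h-h_1)<4u^2,$$
and (2.4) gives $v^+<0$. Thus $v(Tz)<0$ when $\mu=0$ and $0<|\Theta|\le\eta$. Now fix $\eta$, and apply Lemma 2.2(a) on the compact set $\hat D\cap\{|\Theta|=\eta\}$ to obtain (c). ∎

We shall fix $w_*\in(\sqrt2,w_1]$ in the next subsection; the numbers $r_*,w_1,\eta$ do not depend on that choice. Define the disjoint closed sets
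$$\mathcal L=\{r\le r_*,\ -w_*\le w\le0\},\qquad \mathcal R=\{w\ge w_*\},$$
and put $\mathcal C^+=\mathcal L\cup\mathcal R$ and $\mathcal C^-=\iota\,\mathcal C^+$. The *critical set of order 1* is $\mathcal C_1=\mathcal C^+\cup\mathcal C^-$. Its complement is the interior of
$$D=\{r\ge r_*,\ |w|\le w_*\}.$$
Lemma 2.3, time reversal and Lemma 2.4(b) give
$$T\mathcal C^+\subset\{w>w_*\},\qquad T(D)\cap\mathcal C^-=\emptyset,\qquad T\mathcal C_2\subset\mathcal C_1\setminus D. \tag{2.6}$$
Moreover, a solution through $\mathcal C^+$ has at most one later outer collision, and a solution through $\mathcal C^-$ has at most one earlier outer collision.

We are left with the two closed sets
$$F_0=D\cap\{\Theta\ge\eta\},\qquad F_1=D\cap\{\Theta\le-\eta\}.$$
Write $F=F_0\cup F_1$. By Lemma 2.2, for small $\mu$ the map $T$ is defined on $F$ and the points of $F_i$ have type $i$. The set $F_1$ is compact, whereas $F_0$ extends to infinity.

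Let $W_-=D\cap\mathcal L$ and $W_+=D\cap\mathcal R$. In view of Lemma 2.4(d), we define the two *walls* of $F_1$ to be $W_-$ and $D\cap\{\Theta=-\eta\}$. The walls of $F_0$ are $D\cap\{\Theta=\eta\}$ and $W_+$. By (2.6) and Lemma 2.4(b,c),
$$TW_\pm\subset\mathcal R\setminus D,\qquad T\big(D\cap\{|\Theta|=\eta\}\big)\subset\mathcal L\setminus D. \tag{2.7}$$

### 2.3. Standard curves

For $0<c<1$, define a function and a quadratic form on $\Sigma$ by
$$g=(1-c)\frac{v^2}2-\frac1r,\qquad Q=r^2\,dv\,dg .$$
The pair $(v,g)$ is a global coordinate system. We measure a tangent vector $\xi=(\delta r,\delta v)$ by
$$\|\xi\|^2=r^{-3/2}\delta r^2+r^{3/2}\delta v^2 .$$
The area form of this metric is $dr\wedge dv$, and $|Q(\xi)|\le C\|\xi\|^2$ on $\hat D$.

**Proposition 2.5.** *One can fix $c\in(0,1)$ so that, for each small $\mu>0$, the following hold.*

(a) *On $\mathcal C_2$, the function $\Theta$ has positive partial derivatives in the coordinates $(v,g)$.*

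(b) *There is $\alpha>0$ such that, on $\hat F=\hat D\cap\{|\Theta|\ge\eta\}$, every tangent vector satisfies*
$$Q(DT\xi)-Q(\xi)\ge\alpha r^{-3/2}\|\xi\|^2.$$

(c) *On $\hat F$, with derivatives taken in the coordinates $(r,v)$,*
$$\|DT\xi\|^2\le(1+Cr^{-3/2})\|\xi\|^2,\qquad \|D^2T(\xi,\xi)\|\le Cr^{-3/2}\|\xi\|^2 .$$

We prove this in Section 3. Having fixed $c$, we choose $w_*\in(\sqrt2,w_1]$ so that
$$c'=\frac1{w_*^2}-\frac{1-c}2>0,$$
and only then choose $\mu_0$. In the coordinates $(v,g)$,
$$D=\Big\{(1-c)\frac{v^2}2-\frac1{r_*}\le g\le-c'v^2,\quad g<0\Big\}, \tag{2.8}$$
which is a convex set.

**Definition 2.6.** A *standard curve* is a smooth compact arc with nonvanishing tangent, which can be oriented so that both $v$ and $g$ are nondecreasing. A standard curve in $F_i$ is *full* if it joins the two walls of $F_i$.

The tangents of a standard curve satisfy $Q\ge0$. Conversely, an arc whose tangents satisfy $Q>0$ is standard. By monotonicity, the standard curves in the compact set $F_1$ have uniformly bounded length.

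**Lemma 2.7** (Invariance). *Let $\gamma\subset F_i$ be a standard curve, and let $j\in\{0,1\}$.*

(a) *$T\gamma$ is standard, and $T\gamma\cap F_j$ is connected or empty.*

(b) *An endpoint of $T\gamma\cap F_j$ is either an endpoint of $T\gamma$ or a point of a wall. If $T\gamma\cap F_j$ is nonempty and contains no endpoint of $T\gamma$, then it is full.*

(c) *If $\gamma$ is full, so is $T\gamma\cap F_j$.*

*Proof.* The curve $T\gamma$ is standard by Proposition 2.5(b); orient it as in the definition. Consider the identities
$$\frac1r=(1-c)\frac{v^2}2-g,\qquad \frac1{w^2}=\frac{1-c}2-\frac g{v^2}.$$
Along the curve, they show that $r$ has positive derivative where $v<0$, and that $w$ has positive derivative where $v>0>g$.

By (2.6) the curve avoids $\mathcal C^-$. It can therefore meet $\partial D$ only by entering $D$ through $W_-$ or by leaving $D$ through $W_+$. Outside $D$ it lies in the disjoint union $\mathcal L\cup\mathcal R$. Once it has left through $W_+$, it remains in $\mathcal R$ and cannot enter again. Thus $T\gamma\cap D$ is connected.

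By Proposition 2.5(a), this last arc crosses the levels $\Theta=\pm\eta$ only upward, and transversally. Statements (a) and (b) follow.

If $\gamma$ is full, then (2.7) shows that $T\gamma$ joins $\mathcal L\setminus D$ to $\mathcal R\setminus D$. It meets both $W_-\subset F_1$ and $W_+\subset F_0$, so (b) implies (c). ∎

For $z\in F_1$, let $N(z)\in\mathbb N\cup\{\infty\}$ be the number of visits of its forward orbit to $F_1$ before the orbit first leaves $F$. Since $Q(\xi)=\delta r\,\delta v+(1-c)vr^2\delta v^2$, we can fix a constant vector $\xi_0=(C_0,1)$ with $Q(\xi_0)>0$ throughout $F_1$. Our principal estimate, proved in Section 4, is the following.

**Proposition 2.8.** *There are $C>0$ and $\vartheta\in(0,1)$ such that every segment $\gamma\subset F_1$ parallel to $\xi_0$ satisfies*
$$\operatorname{length}\{z\in\gamma:N(z)\ge n\}\le C\vartheta^n\qquad(n\ge1).$$

*Proof of the Main Theorem.* By Lemma 2.1, scaling and Fubini's theorem, it suffices to treat $E=-1$. A trapped solution defines an infinite orbit $(z_n)$ of $T$ and has infinitely many outer collisions. Consequently $z_n$ never lies in $\mathcal C^+$, and it does not lie in $\mathcal C^-$ once two outer collisions have occurred. By (2.6), it also eventually avoids $\mathcal C_2$.

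The solution therefore passes through an interior point of $F_1$ at which $N=\infty$. These points have zero area, by Proposition 2.8 and Fubini's theorem. The regularized flow is smooth and transverse to $\Sigma$, so the solutions through them form a null subset of the energy level. ∎

## 3. Expansion and distortion

Write $Q=Q_0+cQ'$, where
$$Q_0=r^2\,dv\,dh,\qquad Q'=-vr^2\,dv^2 .$$
For a quadratic form $S$, put $\Delta S(\xi)=S(DT\xi)-S(\xi)$. The monotonicity of $Q_0$ in the next lemma is Wojtkowski's computation [18], adapted to the Kepler potential.

**Lemma 3.1.** *Let $\mu=0$. At a regular point of type $1$, the form $\Delta Q_0$ is positive definite. At a regular point of type $0$, it is positive semidefinite, and $\Delta Q'$ is positive on its nonzero null vectors.*

*Proof.* Take a one-parameter family of limit motions of energy $-1$, and denote differentiation in the parameter by $\delta$. Put
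$$k=\delta h,\qquad \theta=r^2\delta v-x^2\delta u .$$
Then $\delta h_1=-\lambda k$. Since $\dot h=0$ and $r^2\dot v=x^2\dot u=-1$, neither $k$ nor $\theta$ changes if the time of observation is allowed to depend on the parameter.

Near an inner collision, observe the family when $x$ has a fixed small value. Then $x^2\delta u=x^2\delta h_1/u$, which tends to zero with $x$. On $\Sigma$ we therefore have
$$\theta=r^2\delta v,\qquad Q_0=\theta k,\qquad Q'=-vr^{-2}\theta^2 .$$

Between collisions,
$$\frac d{dt}(r^2\delta v)=2rv\,\delta v+\frac{2\,\delta r}r=2rk,$$
and the same computation applies to the inner planet. Hence
$$\dot k=0,\qquad \dot\theta=2(r+\lambda x)k .$$
A free flight thus acts by $(\theta,k)\mapsto(\theta+sk,k)$ with $s>0$, and increases $\theta k$ by $sk^2$.

At an outer collision, observe the family at the collision time, when $x=r=\rho$. Then $\theta=-\rho^2\delta d$, so $\theta^+=-\theta$. The energy relation, multiplied by $a$, reads
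$$\frac{V^2}2+\frac{ab\,d^2}2-\frac1\rho=-a .$$
Together with (2.4), it gives
$$h+h^+=V^2+a^2d^2-\frac2\rho=-2a+a(a-b)d^2 .$$
Differentiating in the parameter, we find
$$(\theta^+,k^+)=-(\theta,\ k+\beta\theta),\qquad \beta=\frac{2a(a-b)d}{\rho^2}>0 .$$
The collision increases $\theta k$ by $\beta\theta^2$.

For type $1$, the total increment is
$$s_1k^2+\beta(\theta+s_1k)^2+s_2(k^+)^2,\qquad s_1,s_2>0,$$
where now $(\theta,k)$ are the initial values. This is positive definite. For type $0$ the increment is $sk^2$. If $k=0$, then $\theta$ is constant, and $\Delta Q'>0$ for $\theta\ne0$ because
$$\frac d{dt}\big(-vr^{-2}\big)=r^{-4}+2v^2r^{-3}>0 .\qquad∎$$

*Proof of Proposition 2.5.* Since $h=g+cv^2/2$ and $\mathcal C_2$ is compact, part (a) follows from Lemma 2.4(a) for every sufficiently small $c$.

For (b), use the components $X=r^{-3/2}\delta r$ and $Y=\delta v$. Then
$$\|\xi\|^2=r^{3/2}(X^2+Y^2),\qquad Q_0=r^{3/2}Y(X+wY),\qquad Q'=-r^{3/2}wY^2 .$$
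We have $\delta\epsilon=-X/2$ and $\delta w=\epsilon^{-1}(Y+wX/2)$. In the region of Lemma 2.2(c), therefore,
$$\begin{aligned}
\delta(\epsilon A)&=-\tfrac12(A+\epsilon A_\epsilon)X+A_w(Y+wX/2),\\
\delta(\epsilon^4B)&=\epsilon^3\big[-\tfrac12(4B+\epsilon B_\epsilon)X+B_w(Y+wX/2)\big].
\end{aligned} \tag{3.1}$$
It follows that one iterate changes each of $\log r,w,X,Y$ by $\epsilon^3$ times a smooth function. The changes of $X$ and $Y$ are linear in $(X,Y)$.

The factor $\epsilon^3$ cancels $r^{3/2}$. So $\Delta Q_0$ and $\Delta Q'$, viewed as quadratic forms in $(X,Y)$, extend continuously to $\epsilon=0$, jointly in all parameters. At $\epsilon=\mu=0$, substituting $A=Pw$ and $B=-P$ gives
$$\Delta Q_0=2P(X+wY)^2,\qquad \Delta Q'=P\big[(1-2w^2)Y^2-4wXY\big].$$
On the kernel $X=-wY$ of the first form, the second equals $P(1+2w^2)Y^2$.

Compactify $\hat F$ by adding $\{\epsilon=0,\ |w|\le w_1\}$, and take $\mu=0$ and $X^2+Y^2=1$. On this compact space, Lemma 3.1 and the last computation show that $\Delta Q_0\ge0$, and that $\Delta Q'>0$ wherever $\Delta Q_0=0$. Hence $\Delta Q_0$ has a positive lower bound on the compact subset $\{\Delta Q'\le0\}$. For small $c>0$ the form $\Delta Q_0+c\,\Delta Q'$ is then positive everywhere.

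Fix such a $c$. By joint continuity, $\Delta Q\ge\alpha(X^2+Y^2)$ for small $\mu$, which is (b).

On compact subsets of $\hat F$, part (c) follows from smoothness, since its constants may depend on $\mu$. For large $r$, the first bound follows from the description of one iterate after (3.1).

For the second bound, the vector fields
$$r\partial_r=\tfrac12(w\partial_w-\epsilon\partial_\epsilon),\qquad r^{-1/2}\partial_v=\partial_w$$
are smooth up to $\epsilon=0$. For $i+j=2$, this gives
$$\partial_r^i\partial_v^j(\epsilon A)=O(r^{-1/2-i+j/2}),\qquad \partial_r^i\partial_v^j(\epsilon^4B)=O(r^{-2-i+j/2}).$$
Using $|\delta r|\le r^{3/4}\|\xi\|$ and $|\delta v|\le r^{-3/4}\|\xi\|$, we obtain $\|D^2T(\xi,\xi)\|\le Cr^{-7/4}\|\xi\|^2$, which suffices. ∎

The expansion per iterate becomes weak at infinity, but the nonlinearity decays at least as fast. This yields a distortion bound independent of the lengths of the excursions. Below, $|\cdot|$ is the Euclidean norm in the coordinates $(r,v)$.

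**Lemma 3.2.** *There are $C>0$ and $\vartheta_0<1$ with the following property. Let $\gamma_j(s)=T^j(z+s\xi_0)$. Suppose $I$ is an interval with $\gamma_j(I)\subset F_{\omega_j}$ for $0\le j\le m$, where $\omega_0=\omega_m=1$ and exactly $n$ of the $\omega_j$ equal $1$. Then*
$$\sup_I|\gamma_m'|\le C\inf_I|\gamma_m'|,\qquad |I|\le C\vartheta_0^n .$$

*Proof.* Fix $s\in I$, and write $\tau_j=r(\gamma_j)^{-3/2}$ and $\ell_j=Q(\gamma_j')^{1/2}$. For a sufficiently small constant $\sigma>0$,
$$\sigma\|\gamma_j'\|^2\le\ell_j^2\le C\|\gamma_j'\|^2 . \tag{3.2}$$
Indeed, the lower bound holds for $j=0$ by the choice of $\xi_0$. It propagates by Proposition 2.5(b,c), because $\sigma+\alpha\tau_j\ge\sigma(1+C\tau_j)$ for small $\sigma$. Part (b) also gives
$$\ell_{j+1}-\ell_j\ge C^{-1}\tau_j\ell_j . \tag{3.3}$$

On $F_1$ the numbers $\tau_j$ are bounded below. Thus $|\gamma_m'|\ge C^{-1}\vartheta_0^{-n}$ for some $\vartheta_0<1$. Since $\gamma_m(I)$ is a standard curve in $F_1$, it has bounded length, and the estimate for $|I|$ follows.

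We next show that, at $\gamma_j(s)$,
$$\|DT^{m-j}\|\le C\ell_m/\ell_j . \tag{3.4}$$
Choose $\zeta\ne0$ with $Q(DT^{m-j}\zeta)=0$. Monotonicity gives $Q(\zeta)\le0$. By (3.2), the angle between the lines spanned by $\zeta$ and $\gamma_j'$ is bounded below, and so is the angle between their images. Preservation of area now implies
$$\|DT^{m-j}\zeta\|\le C(\ell_j/\ell_m)\|\zeta\|\le C\|\zeta\|.$$
Decomposing any vector along $\zeta$ and $\gamma_j'$ proves (3.4).

Since $\gamma_0''=0$, the chain rule gives
$$\gamma_m''=\sum_{j<m}DT^{m-j-1}\,D^2T(\gamma_j',\gamma_j').$$
By Proposition 2.5(c) and (3.2)–(3.4),
$$\|\gamma_m''\|\le C\sum_{j<m}\frac{\ell_m}{\ell_{j+1}}\tau_j\ell_j^2\le C\ell_m\sum_{j<m}(\ell_{j+1}-\ell_j)\le C\ell_m^2 .$$
The two norms are equivalent on $F_1$, so $\big|(\log|\gamma_m'|)'\big|\le C|\gamma_m'|$. Integrating over $I$, and using again that $\gamma_m(I)$ has bounded length, completes the proof. ∎

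## 4. Comparison with a shift

Lemma 2.7 says that $T$ acts on standard curves like a shift on two symbols. We use this to prove the two remaining statements.

*Proof of Proposition 2.8.* Write the segment as $z+s\xi_0$ with $s\in I$, and let $\gamma_j$ be as in Lemma 3.2. For a word $\omega=(\omega_0,\dots,\omega_m)$ with $\omega_0=1$, set
$$I_\omega=\{s\in I:\gamma_j(s)\in F_{\omega_j}\text{ for }0\le j\le m\}.$$
Every nonempty $I_\omega$ has the following properties:

1. It is a closed interval, possibly a single point.
2. Each of its endpoints either belongs to $\partial I$ or is sent by $\gamma_m$ to a wall.
3. If it does not meet $\partial I$, then $\gamma_m(I_\omega)$ is full.

These follow by induction from Lemma 2.7(a,b). For the third, note that a point sent to a wall leaves $D$ at the next step, by (2.7). Hence an interval $I_{\omega j}$ which misses $\partial I$ contains neither endpoint of $I_\omega$.

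The compact wall $W_-$ is mapped into the open set $\{w>w_*\}$, and so is a neighborhood of it. Every full curve in $F_1$ therefore has an initial arc of length at least $C^{-1}$ which leaves $F$ at the next step. Its total length is at most $C$.

Let $L_n$ be the measure of $\{s\in I:N(\gamma_0(s))\ge n\}$. This set is the disjoint union of the $I_\omega$ over the words which contain exactly $n$ ones and end in $1$.

If such an $I_\omega$ misses $\partial I$, the preceding paragraph and Lemma 3.2 show that $N=n$ on at least a fixed proportion $p\in(0,1)$ of it. At most two of the intervals meet $\partial I$, and each has length at most $C\vartheta_0^n$. Thus
$$L_{n+1}\le(1-p)L_n+2C\vartheta_0^n .$$
The proposition follows for any $\vartheta$ with $\max(1-p,\vartheta_0)<\vartheta<1$. ∎

*Proof of Theorem 1.5.* Rescale to $E=-1$. A solution with infinitely many collisions of each kind in both directions of time avoids $\mathcal C_1$, and hence $\mathcal C_2$. Its whole $T$-orbit lies in $F$. By Lemma 2.1, this applies to every solution trapped in both directions.

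Conversely, consider a two-sided orbit in $F$ which visits $F_1$ infinitely often in both directions. On the compact set $F_1$, return times are bounded below and $r$ is bounded above. The corresponding solution is therefore defined for all time and trapped in both directions.

Replace each $n_k$ by the block consisting of $n_k-1$ zeros followed by a one. We must show that each $\omega\in\{0,1\}^{\mathbb Z}$ with infinitely many ones in both directions is the itinerary of exactly one orbit.

*Existence.* The arc $\{r=r_*,\ 0\le w\le w_*\}$ is a standard curve in $D$ joining $W_-$ to $W_+$. Its initial part, up to the level $\Theta=-\eta$, is a full curve in $F_1$.

For each $k$ with $\omega_k=1$, Lemma 2.7(c) and the intersection of nested compact arcs give an orbit $(z_j)_{j\ge k}$ with $z_j\in F_{\omega_j}$. Let $k\to-\infty$. A diagonal subsequence converges at every index $j$ with $\omega_j=1$, because $F_1$ is compact. Since $T$ is continuous on the closed sets $F_i$, it converges at every index, to an orbit with itinerary $\omega$.

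*Uniqueness.* Suppose distinct points $z,z'$ both have itinerary $\omega$. The points $\iota z,\iota z'$ have two-sided orbits in $D$, hence in $F$ by (2.6). They too share an itinerary, since itineraries count outer collisions. As $\iota$ reverses $v$ and preserves $g$, we may assume that
$$\big(v(z)-v(z')\big)\big(g(z)-g(z')\big)\ge0 .$$

Join $z$ to $z'$ by a segment $\gamma$ in the coordinates $(v,g)$. It is a standard curve. It lies in $D$ by (2.8), and then in $F_{\omega_0}$ by Proposition 2.5(a). Induction using Lemma 2.7(a) gives $T^j\gamma\subset F_{\omega_j}$ for all $j\ge0$.

By Proposition 2.5(b), $Q$ is positive on the tangents of $T\gamma$, never decreases, and gains a fixed factor at each later visit to $F_1$. The lengths of $T^j\gamma$ at these visits tend to infinity. This is impossible for standard curves in $F_1$.

*Boundedness.* If $(n_k)_{k\ge0}$ is bounded, the forward orbit lies in finitely many continuous images of compact subsets of $F_1$. It stays in a compact subset of $F$, so the solution is bounded.

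Conversely, let the solution be bounded in the future. Its orbit stays in a compact subset of $F$, so the times between inner collisions are bounded below. Also $r\le C$ and, by (2.1), $\ddot r\le-C^{-1}$ between outer collisions, which bounds the times between those collisions from above. Thus $(n_k)_{k\ge0}$ is bounded. ∎

## Appendix A. Proof of Lemma 2.2

Part (b) is continuous dependence in the variables introduced in the next paragraph. For (a), we divide a regular limit motion into pieces on which $y>0$ and at most one short passage through an outer collision.

*Away from outer collisions.* Use Levi-Civita's variables $x=\zeta^2$ and $dt=x\,ds$. With primes denoting derivatives in $s$, the equations are
$$\zeta''=\tfrac12(h_1+xf)\zeta,\qquad r'=xv,\qquad v'=x\ddot r,\qquad t'=x. \tag{A.1}$$
Here $f$ and $\ddot r$ are given by (2.1), and (2.3) expresses $h_1$ as a function of $(x,r,v,\lambda,E,\mu)$. The system is smooth in all variables and parameters while $y>0$, including at $\mu=0$. At an inner collision $\zeta=0$ and $|\zeta'|=1/\sqrt2$, so the crossing of $\Sigma$ is transverse.

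*Through an outer collision.* Put
$$e=\frac{\dot y^2}2-\frac{(1+\lambda)\mu}y .$$
At the collision of a regular limit motion, $x>0$ and $e=d^2/2>0$. Choose $y_0>0$ so small that both remain bounded away from zero during the passage through $\{y\le y_0\}$.

On the incoming and outgoing legs, use $y$ as the independent variable. By (2.2),
$$\frac d{dy}(t,Z,\dot Z)=\pm\Big(2e+\frac{2(1+\lambda)\mu}y\Big)^{-1/2}(1,\dot Z,\ddot Z),\qquad \frac{de}{dy}=\frac{1-\mu}{x^2}-\frac{1-\mu}{(x+y)^2},$$
where $x=Z-by$. The regularized bounce matches the values of $(t,Z,\dot Z,e)$ at $y=0$. For $\mu=0$ this is exactly the collision rule of the limit system.

Near the given motion, the right-hand sides and each of their derivatives in the unknowns are bounded uniformly for $0<y\le y_0$ and small $\mu\ge0$. For each $y>0$ they are jointly continuous in the unknowns and the parameters. Dominated convergence and Gronwall's inequality show that the passage map and its derivatives are jointly continuous up to $\mu=0$. The crossings of $\{y=y_0\}$ are transverse, so composing with the flow of (A.1) proves (a).

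*Near infinity.* We have
$$v=\epsilon w,\qquad \epsilon^2y=1-(1-\mu)\epsilon^2x,\qquad \epsilon^2(x+y)=1+\mu\epsilon^2x .$$
Hence $h_1$, $f$ and $\Phi=r^2\ddot r$ are smooth functions of $(x,\epsilon,w,\lambda,\mu)$ near $\epsilon=0$. Their values at $\epsilon=0$ are $-1/(1-\mu)$, $0$ and $-M$, respectively. System (A.1) becomes the smooth system
$$\zeta''=\tfrac12(h_1+xf)\zeta,\qquad \epsilon'=-\tfrac12x\epsilon^4w,\qquad w'=x\epsilon^3\big(w^2/2+\Phi\big).$$
At $\epsilon=0$, the variable $\zeta$ is a harmonic oscillator and returns transversally to zero. For small initial $\epsilon$ and $|w|\le2$, the first return time $s_1$ is therefore smooth, and $y$ stays positive until then.

The ratio
$$\kappa(s)=\frac{\epsilon(s)}{\epsilon(0)}=\exp\Big(-\tfrac12\int_0^sx\epsilon^3w\,ds\Big)$$
extends smoothly to $\epsilon(0)=0$, where it equals $1$. Integrating $r'=x\epsilon w$ and $v'=x\epsilon^4\Phi$ gives the formula in (c), with
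$$A=\int_0^{s_1}x\,\kappa\,w\,ds,\qquad B=\int_0^{s_1}x\,\kappa^4\,\Phi\,ds .$$
At $\epsilon=\mu=0$, the variable $w$ is constant, $\Phi=-1$ and $\int_0^{s_1}x\,ds=P$. Thus $A=Pw$ and $B=-P$. ∎

## References

1. V. M. Alekseev, Quasirandom dynamical systems I, II, III, *Math. USSR Sbornik* 5–7 (1968–69).
2. V. M. Alekseev, Final motions in the three-body problem and symbolic dynamics, *Russian Math. Surveys* 36 (1981).
3. R. Bowen and D. Ruelle, The ergodic theory of Axiom A flows, *Invent. Math.* 29 (1975).
4. J. Chazy, Sur l'allure du mouvement dans le problème des trois corps quand le temps croît indéfiniment, *Ann. Sci. École Norm. Sup.* 39 (1922).
5. J. De Simoi, Fermi acceleration in anti-integrable limits of the standard map, *Comm. Math. Phys.* 321 (2013); arXiv:1204.5667.
6. D. Dolgopyat, Bouncing balls in non-linear potentials, *Discrete Contin. Dyn. Syst.* 22 (2008).
7. A. Gorodetski and V. Kaloshin, Hausdorff dimension of oscillatory motions for restricted three body problems, preprint.
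8. M. Guardia, P. Martín, J. Paradela and T. M. Seara, Hyperbolic dynamics and oscillatory motions in the 3 body problem, arXiv:2207.14351.
9. M. Guardia, P. Martín and T. M. Seara, Oscillatory motions for the restricted planar circular three body problem, *Invent. Math.* 203 (2016).
10. J. Hietarinta and S. Mikkola, Chaos in the one-dimensional gravitational three-body problem, *Chaos* 3 (1993).
11. S. R. Kaplan, Symbolic dynamics of the collinear three-body problem, *Contemp. Math.* 246 (1999).
12. R. McGehee, A stable manifold theorem for degenerate fixed points with applications to celestial mechanics, *J. Differential Equations* 14 (1973).
13. R. McGehee, Triple collision in the collinear three-body problem, *Invent. Math.* 27 (1974).
14. K. R. Meyer and Q. Wang, The collinear three-body problem with negative energy, *J. Differential Equations* 119 (1995).
15. J. Moser, *Stable and Random Motions in Dynamical Systems*, Princeton University Press, 1973.
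16. D. G. Saari and Z. Xia, The existence of oscillatory and superhyperbolic motion in Newtonian systems, *J. Differential Equations* 82 (1989).
17. K. Sitnikov, The existence of oscillatory motions in the three-body problem, *Soviet Physics Dokl.* 5 (1960).
18. M. P. Wojtkowski, The system of one-dimensional balls in an external field II, *Comm. Math. Phys.* 127 (1990).
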